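\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\PP{\mathbb{P}}
\def\II{\mathcal{I}}
\def\EE{\mathcal{E}}
\def\bt{\mathbf{t}}
\def\bu{\mathbf{u}}
\def\bv{\mathbf{v}}
\def\one{\mathbf{1}}
\def\eps{\varepsilon}
\def\lexc{\leq_{\operatorname{exc}}}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\vol}{vol}
\allowdisplaybreaks

\begin{document}

\title[A Cartan-Nochka theorem for K\"ahler varieties]{A Cartan-Nochka theorem for K\"ahler varieties and their Albanese fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

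\begin{abstract}
We prove a Second Main Theorem for Zariski dense entire curves in a compact K\"ahler manifold of dimension $n$ and irregularity $b$. The targets are closed analytic subspaces in $m$-subgeneral position, and the coefficient is $2m-n+1-b$. It is optimal whenever $0\leq b<n\leq m$. We also prove the Ru-Vojta inequality for K\"ahler classes, in a form relative to the Albanese map that includes the vanishing of defects on complex tori. One consequence is a Second Main Theorem for moving hypersurfaces of arbitrarily fast growth that are parametrized by an abelian variety. The proofs use no Wronskians and no linear systems. They apply Jensen's formula on a large power of the variety to an auxiliary plurisubharmonic function, which is found by counting Monge-Amp\`ere mass.
\end{abstract}

\maketitle

\section{Introduction}

By the theorems of Cartan and Nochka \cite{Noc}, the defects of a linearly nondegenerate entire curve in $\PP^n$ along hyperplanes in $m$-subgeneral position add up to at most $2m-n+1$. For targets in general position, Ru \cite{Ru} and Ru and Vojta \cite{RV} carried this theory over to projective varieties. For subgeneral position, Heier and Levin obtained the following result, together with its Diophantine counterpart.

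\begin{theorem}[Heier-Levin \cite{HL}]\label{tHL}
Let $D_1,\ldots,D_q$ be effective Cartier divisors in $m$-subgeneral position on a complex projective variety $X$ of dimension $n$. Assume that $I\mapsto\codim\bigcap_{i\in I}D_i$ is subadditive. If $H$ is ample, $f:\CC\to X$ is holomorphic with Zariski dense image, and $\eps>0$, then
\[
\sum_{i=1}^q\epsilon_{D_i}(H)\,m_f(r,D_i)\lexc\left(\tfrac32(2m-n+1)+\eps\right)T_{f,H}(r).
\]
\end{theorem}

Here $\epsilon_{D}(H)$ is the Seshadri constant, and $\lexc$ allows an exceptional set of radii of finite Lebesgue measure.

These extensions are all reduced to Cartan's theorem by means of a linear system. They therefore need a polarization, and they take no account of holomorphic $1$-forms. Such forms matter: on an abelian variety all defects vanish \cite{SY,NWY}, by a separate theory going back to Bloch. In this paper we treat both theories by one argument, which works on every compact K\"ahler manifold.

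A \emph{K\"ahler variety} $(X,\omega)$ will mean an irreducible closed analytic subset $X$ of a compact K\"ahler manifold with K\"ahler form $\omega$. A \emph{subspace} of $X$ will mean a closed analytic subspace, possibly nonreduced, whose support is neither empty nor all of $X$. We fix the following data throughout:
\begin{itemize}
\item a K\"ahler variety $(X,\omega)$ of dimension $n\geq1$;
\item a surjective holomorphic map $\alpha:X\to A$ onto a compact complex torus of dimension $b\geq0$, with general fiber of dimension $\ell=n-b$;
\item a holomorphic map $f:\CC\to X$ with Zariski dense image.
\end{itemize}
One may always take $A$ to be a point. If $X$ is smooth, one may take for $\alpha$ the Albanese map, which is surjective by the Bloch-Ochiai theorem (see \cite{NWbook}). Then $b=h^{1,0}(X)$.

\begin{theorem}\label{nochka}
Let $Y_1,\ldots,Y_q$ be subspaces of $X$ in $m$-subgeneral position, and let $\eps>0$. Then
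\[
\sum_{i=1}^q\epsilon_{Y_i}(\omega)\,m_f(r,Y_i)\lexc(2m-n+1-b+\eps)\,T_{f,\omega}(r).
\]
\end{theorem}

In general position the coefficient is $n+1-b$. It cannot be lowered for any $b<n$, whether or not $A$ is algebraic.

\begin{example}\label{sharp}
Let $\ell\geq1$, $X=\PP^\ell\times A$ and $\omega=\omega_{FS}+\omega_A$, with $\omega_A$ flat. Take $m-n+1$ copies of the hyperplane $x_0=0$ and $m-b$ general hyperplanes through $[1:0:\cdots:0]$. Their preimages in $X$ are $2m-n+1-b$ divisors $Y_i$ in $m$-subgeneral position, with $\epsilon_{Y_i}(\omega)=1$. Let $g:\CC\to A$ be a dense one-parameter subgroup and put
\[
f(z)=\left([\exp(z^{\ell+3}):\exp(z^3):\exp(z^4):\cdots:\exp(z^{\ell+2})],\ g(z)\right).
\]
The maps $g,\ x_2/x_1,\ldots,x_\ell/x_1,\ x_0/x_1$ have strictly increasing orders of growth, so $f$ is Zariski dense. We have $T_{f,\omega}(r)\asymp r^{\ell+3}$, while each $Y_i$ has counting function $O(r^{\ell+2})$. Hence $m_f(r,Y_i)\sim T_{f,\omega}(r)$ for every $i$.
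\end{example}

Call a subspace $Y$ \emph{horizontal} if $\alpha(\Supp Y)=A$, and \emph{vertical} otherwise. For horizontal $Y$ we define in Section \ref{prelim} a relative beta constant $\beta^\alpha_Y(\omega)$ and a relative Seshadri constant $\epsilon^\alpha_Y(\omega)\geq\epsilon_Y(\omega)$. They are obtained by adding to $\omega$ a large multiple of a K\"ahler form of $A$. When $b=0$ they are the usual constants. Our next result is the K\"ahler and relative form of the Ru-Vojta theorem.

\begin{theorem}\label{main}
Let $\eps>0$.
\begin{enumerate}
\item[(i)] If $Y$ is a vertical subspace, then $m_f(r,Y)\lexc\eps\,T_{f,\omega}(r)$.
\item[(ii)] If $Y_1,\ldots,Y_q$ are horizontal subspaces, in any position, then
\[
\int_0^{2\pi}\max_i\beta^\alpha_{Y_i}(\omega)\lambda_{Y_i}(f(re^{i\vartheta}))\frac{d\vartheta}{2\pi}\lexc(1+\eps)\,T_{f,\omega}(r).
\]
\item[(iii)] If in addition $X$ is smooth and $Y_1,\ldots,Y_q$ intersect properly, then
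\[
\sum_{i=1}^q\beta^\alpha_{Y_i}(\omega)\,m_f(r,Y_i)\lexc(1+\eps)\,T_{f,\omega}(r).
\]
\end{enumerate}
\end{theorem}

The weighted inequality of \cite{HL} also has a relative form, in which only the position of the targets on a general fiber matters.

\begin{theorem}\label{weighted}
Let $Y_1,\ldots,Y_q$ be horizontal subspaces, let $c_1,\ldots,c_q,\Delta\geq0$, and let $\eps>0$. Let $F$ be a general fiber of $\alpha$. Then
\[
\int_0^{2\pi}\max_J\sum_{j\in J}c_j\epsilon^\alpha_{Y_j}(\omega)\lambda_{Y_j}(f(re^{i\vartheta}))\frac{d\vartheta}{2\pi}\lexc(\Delta(\ell+1)+\eps)\,T_{f,\omega}(r).
\]
Here $J$ runs over the subsets of $\{1,\ldots,q\}$ such that
$\sum_{i\in I}c_i\leq\Delta\codim_F\left(F\cap\bigcap_{i\in I}Y_i\right)$
for every $I\subset J$ for which this intersection is nonempty.
\end{theorem}

This allows moving targets that are not small compared with the curve.

\begin{corollary}\label{moving}
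Let $A$ be an abelian variety and let $f=(h,g):\CC\to\PP^\ell\times A$ have Zariski dense image. Let $D_1,\ldots,D_q$ be effective divisors on $\PP^\ell\times A$ that cut out hypersurfaces of degrees $d_i\geq1$ in general position on a general fiber $\PP^\ell$. Then for every $\eps>0$,
\[
\sum_{i=1}^q\frac1{d_i}m_f(r,D_i)\lexc(\ell+1+\eps)T_h(r)+\eps\,T_g(r).
\]
\end{corollary}

The proofs have three ingredients. First, we restrict a plurisubharmonic function on $X^N$ to the curves $z\mapsto(f(e^{c_1}z),\ldots,f(e^{c_N}z))$ with very small $c_k$. These curves together are Zariski dense in $X^N$, so no nonvanishing lemma is needed. Second, we construct that function from the law of large numbers, with Monge-Amp\`ere mass playing the role of dimension in Siegel's lemma. Third, we obtain Nochka weights by solving a quadratic optimization problem for the slope of the Monge-Amp\`ere energy.

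Section \ref{prelim} contains the definitions and the results that we quote. Theorem \ref{main} is proved in Section \ref{proofmain}. Section \ref{relations} compares our results with earlier work and records the sources of the ideas. Theorems \ref{weighted} and \ref{nochka} are proved in Sections \ref{secweighted} and \ref{secnochka}.

\section{Definitions and preliminaries}\label{prelim}

We put $dd^c=\frac i\pi\partial\bar\partial$. For a smooth closed real $(1,1)$-form $\theta$, a \emph{$\theta$-psh} function is a quasi-plurisubharmonic function $\psi\not\equiv-\infty$ with $\theta+dd^c\psi\geq0$. We do not distinguish forms and divisors from their classes. We write $\oint_r w$ for the mean of $w$ on the circle $|z|=r$, and we set $0\cdot\infty=0$.

\subsection{Weil functions and characteristic functions}
A \emph{Weil function} of a subspace $Y$ is a continuous function $\lambda_Y:X\to[0,\infty]$ that is locally of the form $-\log\max_j|g_j|+O(1)$, where the $g_j$ generate the ideal $\II_Y$. It is unique up to $O(1)$, and $\lambda_{Y\cap Y'}=\min\{\lambda_Y,\lambda_{Y'}\}+O(1)$. We set
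\[
m_f(r,Y)=\oint_r\lambda_Y\circ f,\qquad
T_{f,\theta}(r)=\int_1^r\frac{dt}t\int_{|z|<t}f^*\theta,\qquad T(r)=T_{f,\omega}(r).
\]

Given finitely many subspaces, there is a resolution $\pi:\tilde X\to X$, with $\tilde X$ a compact K\"ahler manifold, on which each $Y$ pulls back to an effective divisor $E$. Then $\lambda_Y\circ\pi=-\log\|s_E\|+O(1)$. The curve $f$ lifts to a Zariski dense curve in $\tilde X$, which we also call $f$. We fix a K\"ahler form $\tilde\omega$ on $\tilde X$.

\subsection{Seshadri constants and beta constants}
With $\vol$ denoting the volume of a $(1,1)$-class \cite{Bou}, put
\[
\epsilon_Y(\omega)=\sup\{\gamma\geq0:\pi^*\omega-\gamma E\text{ is nef}\},\qquad
\beta_Y(\omega)=\int_0^\infty\frac{\vol(\pi^*\omega-\tau E)}{\vol(\pi^*\omega)}\,d\tau.
\]
For the class of an ample divisor these are the constants of \cite{HL} and \cite{RV}.

Write $A=\CC^b/\Gamma$, and let $\omega_A=dd^c|w|^2$ and $\chi=\alpha^*\omega_A$. Note that $\chi^{b+1}=0$. For horizontal $Y$, define
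\[
\epsilon^\alpha_Y(\omega)=\lim_{R\to\infty}\epsilon_Y(\omega+R\chi),\qquad
\beta^\alpha_Y(\omega)=\limsup_{R\to\infty}\beta_Y(\omega+R\chi).
\]
The first limit is nondecreasing. If $\pi^*(\omega+R\chi)-\tau E$ is pseudoeffective, then intersecting with $\pi^*\chi^b\wedge\tilde\omega^{\ell-1}$ gives
\begin{equation}\label{tau0}
\tau\leq\tau_0,\qquad\text{with $\tau_0$ independent of $R$.}
\end{equation}
So both constants are finite.

\subsection{Position}
Let $Y_I=\bigcap_{i\in I}Y_i$, with $Y_\emptyset=X$, and let $\dim\emptyset=-1$. Following \cite{HL}, we say that $Y_1,\ldots,Y_q$ are in \emph{$m$-subgeneral position}, for an integer $m\geq n$, if $\codim Y_I\geq|I|+n-m$ whenever $|I|\leq m+1$. The case $m=n$ is \emph{general position}. On a manifold, the $Y_i$ \emph{intersect properly} if at each point the ideals of those $Y_i$ through the point are generated by disjoint parts of one regular sequence.

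For a general fiber $F$ of $\alpha$, put
\[
\kappa(I)=\ell-\dim(Y_I\cap F).
\]
If $Y_I$ maps onto $A$, then $\codim Y_I\leq\kappa(I)\leq\ell$. Otherwise $\kappa(I)=\ell+1$.

\subsection{Results from pluripotential theory}
Let $(Z,\Omega)$ be a compact connected K\"ahler manifold of dimension $D$. For an $\Omega$-psh function $\psi$, let $\Omega_\psi^D$ be the non-pluripolar Monge-Amp\`ere measure. It has no mass on $\{\psi=-\infty\}$, and on $\{\psi>-C\}$ it equals the Bedford-Taylor measure of $\max\{\psi,-C\}$. We use the following facts.
\begin{enumerate}
\item[(P1)] A big class contains a closed positive current whose potentials are locally bounded off a proper analytic subset \cite{Dem}. Its volume is the non-pluripolar mass of a current with minimal singularities \cite{BEGZ}. A closed semipositive form $\theta$ with $\int\theta^D>0$ is big \cite{Bou}.
\item[(P2)] Let $h$ be bounded, upper semicontinuous and quasi-continuous, and let $u$ be the largest $\Omega$-psh function below $h$. Then $\Omega_u^D$ is carried by $\{u=h\}$ \cite[Section 2]{GLZ}.
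\item[(P3)] If $u\leq v$ are bounded and $\Omega$-psh, then $\Omega_u^D\leq\Omega_v^D$ on $\{u=v\}$. This is the standard inequality for the Monge-Amp\`ere measure of a maximum.
\item[(P4)] If $\psi$ is $\Omega$-psh, $\phi$ is of class $C^2$ and $\psi\leq\phi$, then $\Omega_\psi^D=(\Omega+dd^c\phi)^D$ on $\{\psi=\phi\}$ \cite{DT}.
\item[(P5)] Let $\psi$ be $\Omega$-psh, and suppose that it is the largest of all $\Omega$-psh functions $u\leq0$ with $u\leq\psi+O(1)$. Then $\Omega_\psi^D\leq\one_{\{\psi=0\}}\Omega^D$ \cite[Theorem 3.8]{DDL1}.
\end{enumerate}

\subsection{The First Main Theorem}
\begin{lemma}\label{fmt}
We have $T_{f,\tilde\omega}(r)=O(T(r))$. For each subspace $Y$, both $m_f(r,Y)$ and the counting function of $E$ are $O(T(r))$, and
$\epsilon_Y(\omega)m_f(r,Y)\leq(1+\eps)T(r)+O(1)$ for every $\eps>0$.
\end{lemma}

\begin{proof}
If $\theta$ is big on $\tilde X$, then (P1) gives a $\theta$-psh function $\psi$ with $\psi\circ f\not\equiv-\infty$. Since $\psi$ is bounded above, Jensen's formula shows that $T_{f,\theta}$ is bounded below. Apply this to $C\pi^*\omega-\tilde\omega$ with $C$ large, and to $(1+\eps)\pi^*\omega-\epsilon_Y(\omega)E$. The lemma follows, because the proximity and counting functions of $E$ add up to $T_{f,E}(r)+O(1)$.
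\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}

We first reduce to the smooth case. Put $\omega_\delta=\pi^*\omega+\delta\tilde\omega$. By Lemma \ref{fmt}, $T_{f,\omega_\delta}\leq(1+O(\delta))T$ for large $r$. The volume is monotone, and
\[
\lim_{R\to\infty}\frac{\vol(\pi^*\omega+R\pi^*\chi)}{\vol(\omega_\delta+R\pi^*\chi)}
=\frac{\int\pi^*(\omega^\ell\wedge\chi^b)}{\int\omega_\delta^\ell\wedge\pi^*\chi^b}=1-O(\delta).
\]
Hence $\beta^{\alpha\circ\pi}_E(\omega_\delta)\geq(1-O(\delta))\beta^\alpha_Y(\omega)$. So \emph{in this section we assume that $(X,\omega)$ is a compact K\"ahler manifold}.

Fix subspaces $Y_1,\ldots,Y_q$ and write $\lambda=(\lambda_{Y_1},\ldots,\lambda_{Y_q})$. On $X^N$, with projections $p_k$ and $\alpha_k=\alpha\circ p_k$, define
\[
\Omega=\sum_{k=1}^Np_k^*\omega,\qquad
\Theta=\sum_{k=2}^N(\alpha_k-\alpha_1)^*\omega_A,\qquad
\Lambda_i=\min_k\lambda_{Y_i}\circ p_k,
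\]
and $\Lambda=(\Lambda_1,\ldots,\Lambda_q)$. Thus $\Lambda_i$ is a Weil function of $Y_i^N$.

\subsection{Shifting the diagonal}
A sufficiently small shift of the variable changes the relevant functions by a bounded amount in the mean.

\begin{lemma}\label{shift}
Let $g:\CC\to\CC^b$ be a lift of $\alpha\circ f$, and let $\eps>0$. For all $r$ outside a set of finite measure there is $\eta=\eta(r)\in(0,1]$ such that
\[
\log(1/\eta)=o(T(r)),\qquad T(re^\eta)\leq(1+\eps)T(r),
\]
and, uniformly for complex $c$ with $|c|\leq\eta$,
\[
\oint_r|\lambda_{Y_i}(f(e^cz))-\lambda_{Y_i}(f(z))|=O(1),\qquad
\oint_r|g(e^cz)-g(z)|^2=O(1).
\]
\end{lemma}

\begin{proof}
Since $T$ is convex in $\log r$, the ratio $T(r)/\log r$ has a limit in $(0,\infty]$. If the limit is finite, let $\delta=1$. Otherwise define $\delta$ by $re^\delta=r+1/T(r)$. In both cases $\log(1/\delta)=o(T(r))$, and $T(re^\delta)\leq(1+\eps)T(r)$ outside a set of finite measure. In the second case this is Borel's growth lemma. Put $\eta=(\delta/T(r))^2$. For large $r$ we have $\eta\leq\delta/4$, and the first two assertions hold.

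We may replace $\lambda_{Y_i}\circ f$ by $w=-\log\|s_{E_i}\circ f\|\geq0$, which is a difference of subharmonic functions. Let $\rho=re^{\delta/2}$. By Lemma \ref{fmt}, $\oint_\rho w=O(T(r))$, and the total variation of $dd^cw$ on $|z|\leq\rho$ is $O(T(r)/\delta)$. With $P$ the Poisson kernel, the Poisson-Jensen formula reads
\[
w(z)=\oint_\rho P(z,\cdot)\,w+\int_{|a|<\rho}\log\left|\frac{\rho(z-a)}{\rho^2-\bar az}\right|dd^cw(a).
\]
Let $|z|=r$ and replace $z$ by $e^cz$. Then $P$ changes by $O(\eta/\delta^2)$, and $\log|\rho^2-\bar az|$ changes by $O(\eta/\delta)$. From $\log(1+u)\leq\sqrt u$ we get, uniformly in $a$,
\[
\oint_r\left|\log\frac{|e^cz-a|}{|z-a|}\right|
\leq\oint_r|e^cz-z|^{1/2}\left(|z-a|^{-1/2}+|e^cz-a|^{-1/2}\right)=O(\sqrt\eta).
\]
Hence $\oint_r|w(e^cz)-w(z)|=O\left((\eta/\delta^2+\sqrt\eta/\delta)T(r)\right)=O(1)$.

Finally, Jensen's formula gives $\oint_{re^\delta}|g|^2=T_{f,\chi}(re^\delta)+O(1)=O(T(r))$. For $j\geq0$ we have $|e^{cj}-1|\leq\eta je^{\eta j}\leq2(\eta/\delta)e^{\delta j}$. By Parseval's identity, $\oint_r|g(e^cz)-g(z)|^2=O(\eta^2\delta^{-2}T(r))=O(1)$.
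\end{proof}

The next proposition turns an auxiliary function on $X^N$ into a Second Main Theorem. The coefficient $L$ does not appear in its conclusion.

\begin{proposition}\label{restrict}
Let $\mathcal V\subset\RR_{\geq0}^q$ be a nonempty finite set. Suppose that for some $N\geq1$ and $L\geq0$ there is an $(\Omega+L\Theta)$-psh function $\Psi$ on $X^N$ with
$\Psi\leq-N\langle\bv,\Lambda\rangle+O(1)$ for all $\bv\in\mathcal V$. Then for every $\eps>0$,
\[
\oint_r\max_{\bv\in\mathcal V}\langle\bv,\lambda\circ f\rangle\lexc(1+\eps)T(r).
\]
\end{proposition}

\begin{proof}
Write $h(\bt)=\max_{\bv}\langle\bv,\bt\rangle$. Let $\mu:Z\to X^N$ be a resolution on which the $Y_i^N$ become divisors $F_i$. Let $B$ be the coefficientwise maximum of the real divisors $N\sum_iv_iF_i$, $\bv\in\mathcal V$. By Siu's decomposition, $\mu^*(\Omega+L\Theta+dd^c\Psi)\geq[B]$. Since $\mu^*\Omega$ is big, so is the class $\mu^*((1+\eps)\Omega+L\Theta)-B$. Take a current in this class as in (P1), add $[B]$, and descend to $X^N$. We obtain a $((1+\eps)\Omega+L\Theta)$-psh function $\Psi'$ that is finite off a proper analytic subset and satisfies
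\[
\Psi'\leq-Nh(\Lambda)+O(1).
\]

The product $f(\CC^*)^N$ is Zariski dense in $X^N$. So there are complex numbers $s_0$ and $a_k$, with $|a_k|\leq1$, such that $\Psi'(f(e^{a_1s_0}),\ldots,f(e^{a_Ns_0}))$ is finite. Choose $U$ on $\CC$ with $dd^cU=f^*\omega$, so that $\oint_\rho U=T(\rho)+\text{const}$. With $z_k=e^{a_ks}z$, put
\[
G(z,s)=\Psi'(f(z_1),\ldots,f(z_N))+(1+\eps)\sum_kU(z_k)+L\sum_k|g(z_k)-g(z_1)|^2.
\]
This function is plurisubharmonic on $\CC^2$ and not identically $-\infty$. Its mean $M(r,\eta)$ on the torus $|z|=r$, $|s|=\eta$ is therefore finite, nondecreasing in $r$, and convex in $\log\eta$. For $r\geq1$ and $\eta\leq1$ it follows that
\[
M(r,\eta)\geq M(1,\eta)\geq M(1,1)-C\log(1/\eta),
\]
with $C$ independent of $r$ and $\eta$.

Now take $\eta=\eta(r)$ from Lemma \ref{shift}. The lower bound becomes $-o(T(r))$. Since $h$ is Lipschitz, the same lemma gives
\[
M(r,\eta)\leq-N\oint_rh(\lambda\circ f)+(1+\eps)^2N\,T(r)+O(1).
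\]
Comparing the two bounds proves the proposition.
\end{proof}

\subsection{The auxiliary function}
The following lemma takes the place of Siegel's lemma. It is a version of \cite[Lemma 5.1]{DDL2} for two different classes.

\begin{lemma}\label{siegel}
Let $\Omega'\leq\Omega''$ be K\"ahler forms on a compact connected manifold of dimension $D$. Let $\Psi_1,\ldots,\Psi_p$ be $\Omega''$-psh functions with
\[
\sum_{j=1}^p\left(\int(\Omega'')^D-\int(\Omega''_{\Psi_j})^D\right)<\int(\Omega')^D.
\]
Then there is an $\Omega'$-psh function $\Psi\leq\min_j\Psi_j$.
\end{lemma}

\begin{proof}
Choose $C_0$ so large that the inequality remains true when each $(\Omega''_{\Psi_j})^D$ is integrated only over $\{\Psi_j>-C_0\}$. For $C>C_0$, let $\Psi_{j,C}=\max\{\Psi_j,-C\}$ and $\nu_{j,C}=(\Omega''_{\Psi_{j,C}})^D$. These measures have total mass $\int(\Omega'')^D$, so
\begin{equation}\label{smallmass}
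\sum_j\nu_{j,C}(\{\Psi_j\leq-C_0\})<\int(\Omega')^D.
\end{equation}
Let $u_C$ be the largest $\Omega'$-psh function below $\min_j\Psi_{j,C}$. It is bounded, and it is also $\Omega''$-psh. By (P2) and (P3),
\[
(\Omega'_{u_C})^D\leq\sum_j\one_{\{u_C=\Psi_{j,C}\}}(\Omega''_{u_C})^D\leq\sum_j\one_{\{u_C=\Psi_{j,C}\}}\nu_{j,C}.
\]
The left side has mass $\int(\Omega')^D$. By \eqref{smallmass}, some set $\{u_C=\Psi_{j,C}\}$ meets $\{\Psi_j>-C_0\}$. Thus $\sup u_C>-C_0$ for all $C$. As $C\to\infty$, the $u_C$ therefore decrease to an $\Omega'$-psh function, which lies below every $\Psi_j$.
\end{proof}

Let $R\geq0$ and let $\phi$ be an $(\omega+R\chi)$-psh function of class $C^2$. Put $\sigma=\omega+R\chi+dd^c\phi$, and consider the probability measure
\[
\mu_\phi=\frac{\sigma^\ell\wedge\chi^b}{\int_X\omega^\ell\wedge\chi^b}.
\]
It does not change when $R$ is increased. Let $\Sigma=\sum_kp_k^*\sigma$, and let $\mu_{N,L}$ be the probability measure on $X^N$ proportional to $(\Sigma+L\Theta)^{nN}$.

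\begin{lemma}\label{lln}
\begin{enumerate}
\item[(a)] For every bounded Borel function $H$ on $X$ and every $\delta>0$,
\[
\lim_{N\to\infty}\lim_{L\to\infty}\mu_{N,L}\left\{\Big|\frac1N\sum_kH(x_k)-\int H\,d\mu_\phi\Big|\geq\delta\right\}=0.
\]
\item[(b)] There is $c>0$, independent of $N$ and $\phi$, such that
\[
\lim_{L\to\infty}\frac{\int(\Omega+L\Theta)^{nN}}{\int(\Sigma+L\Theta)^{nN}}\geq c.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
If $b=0$, then $\mu_{N,L}=\mu_\phi^{\otimes N}$, part (a) is the weak law of large numbers, and $c=1$. Let $b\geq1$. The form $\Theta$ is the pullback of a K\"ahler form under a surjection $X^N\to A^{N-1}$. So $(\Sigma+L\Theta)^{nN}$ is a polynomial in $L$ of degree $b(N-1)$. Its leading coefficient is a combination, with positive multinomial coefficients, of the measures
\begin{equation}\label{terms}
\Theta^{b(N-1)}\wedge\bigwedge_kp_k^*\sigma^{m_k},\qquad\sum_km_k=N\ell+b.
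\end{equation}
As $L\to\infty$, the measure $\mu_{N,L}$ converges in total variation to the normalized leading coefficient.

Since $\Theta$ comes from $A^N$, the term \eqref{terms} vanishes unless $m_k\geq\ell$ for all $k$. In that case $J=\{k:m_k>\ell\}$ has between $1$ and $b$ elements. Fix $j\in J$. Automorphisms of $A^{N-1}$ preserve Haar measure, so $\Theta^{b(N-1)}$ is a positive constant times $\bigwedge_{k\neq j}(\alpha_k-\alpha_j)^*\omega_A^b$. For $k\notin J$, the variable $x_k$ then occurs in \eqref{terms} only through the $(n,n)$-form $(\alpha_k-\alpha_j)^*\omega_A^b\wedge p_k^*\sigma^\ell$. This form must supply all $2n$ differentials of $x_k$, so it may be replaced by $p_k^*(\chi^b\wedge\sigma^\ell)$. Thus \eqref{terms} is the product of a measure on $X^J$ with $N-|J|$ copies of $\mu_\phi$.

The limit of $\mu_{N,L}$ is therefore a mixture of probability measures, under each of which at least $N-b$ coordinates are independent with law $\mu_\phi$. Chebyshev's inequality gives (a).

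The integrals in (b) depend only on cohomology classes, so we may take $\phi=0$. Then $\sigma^\ell\wedge\chi^b=\omega^\ell\wedge\chi^b$, and $\sigma\leq C\omega$ for some $C\geq1$. Since $\sum_{k\in J}m_k\leq b(\ell+1)$, replacing $\sigma$ by $\omega$ divides the mass of \eqref{terms} by at most $C^{b(\ell+1)}$. This proves (b).
\end{proof}

\begin{definition}\label{admissible}
A vector $\bv\in\RR_{\geq0}^q$ is \emph{admissible} if there are $R$ and $\phi$ as above, a constant $C$, and a bounded Borel map $\mathbf H:X\to\RR^q_{\geq0}$ with $\int\mathbf H\,d\mu_\phi=\bv$, such that the following holds. For each $y\in X$ there is an $(\omega+R\chi)$-psh function $\psi_y$ with
\[
\psi_y\leq\phi,\qquad\psi_y(y)=\phi(y),\qquad\psi_y\leq-\langle\mathbf H(y),\lambda\rangle+C.
\]
\end{definition}

\begin{proposition}\label{aux}
Let $\bv_1,\ldots,\bv_p$ be admissible and let $0<\delta<1$. For suitable $N$ and $L$ there is an $(\Omega+L\Theta)$-psh function $\Psi$ on $X^N$ with
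\[
\Psi\leq-(1-\delta)N\langle\bv_j,\Lambda\rangle+O(1),\qquad j=1,\ldots,p.
\]
Consequently $\oint_r\max_j\langle\bv_j,\lambda\circ f\rangle\lexc(1+\eps)T(r)$ for every $\eps>0$.
\end{proposition}

\begin{proof}
We may use the same $R$ for all $j$. Put $\Omega'=\Omega+L\Theta$ and $\Omega''=\Omega'+R\sum_kp_k^*\chi$. Fix $j$, with its data $\phi$, $\mathbf H$, $\psi_y$. Let $S$ be the set of $(y_1,\ldots,y_N)\in X^N$ such that $\frac1N\sum_k\mathbf H(y_k)\geq(1-\delta)\bv_j$ in every coordinate. By Lemma \ref{lln} we can choose $N$, and then $L$, so that for every $j$,
\[
\mu_{N,L}(S)>1-\frac c{2p},\qquad\int(\Omega')^{nN}>\frac c2\int(\Omega'')^{nN}.
\]
Let $\Psi_j$ be the upper semicontinuous regularization of
\[
(x_1,\ldots,x_N)\longmapsto\sup_{(y_k)\in S}\sum_k\psi_{y_k}(x_k).
\]
It is $\Omega''$-psh, and $\Psi_j\leq-(1-\delta)N\langle\bv_j,\Lambda\rangle+NC$. Moreover $\Psi_j\leq\sum_k\phi(x_k)$, with equality on $S$. By (P4),
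\[
\int(\Omega''_{\Psi_j})^{nN}\geq\int_S(\Sigma+L\Theta)^{nN}>\left(1-\frac c{2p}\right)\int(\Omega'')^{nN}.
\]
Lemma \ref{siegel} now provides $\Psi$. The last assertion follows from Proposition \ref{restrict}.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i) Let $Y$ be vertical and let $N>b$. Consider the map $d=(\alpha_k-\alpha_1)_{k\geq2}:X^N\to A^{N-1}$. The analytic set $W=d(\Supp Y^N)$ has dimension at most $N(b-1)<b(N-1)$. There is a quasi-psh function $\rho=-\lambda_W+O(1)$ on $A^{N-1}$ \cite[Lemma 2.1]{DP}. By the Nullstellensatz, $\rho\circ d\leq-c\,\lambda_{Y^N}+O(1)$ for some $c>0$. For any $K>0$, the function $K\rho\circ d$ is $L\Theta$-psh once $L$ is large. Proposition \ref{restrict} gives $(cK/N)\,m_f(r,Y)\lexc2T(r)$. Since $K$ is arbitrary, (i) follows.

(ii) Let $Y=Y_i$, $\omega_R=\omega+R\chi$ and $\delta>0$. Let $\mathcal T$ be the set of $\tau\in\delta\mathbb Z_{\geq0}$ for which $\pi^*\omega_R-\tau E$ is big. By \eqref{tau0}, $\mathcal T\subset[0,\tau_0]$. For $\tau\in\mathcal T$, let $\psi_\tau$ be the regularized supremum of all $\omega_R$-psh functions $\psi\leq0$ with $\psi\leq-\tau\lambda_Y+O(1)$.

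For these $\psi$, the functions $\pi^*\psi-\tau\log\|s_E\|$ are potentials of closed positive currents in the class $\pi^*\omega_R-\tau E$. Up to additive constants, all such potentials occur. They have a common upper bound on a nonempty open set, and hence everywhere. So $\psi_\tau\leq-\tau\lambda_Y+O(1)$, and the corresponding current has minimal singularities. By (P1) and (P5),
\[
\int_{\{\psi_\tau=0\}}\omega_R^n\geq\vol(\pi^*\omega_R-\tau E).
\]
The sets $\{\psi_\tau=0\}$ decrease as $\tau$ grows, and $\psi_0=0$. Put $H(y)=\max\{\tau\in\mathcal T:\psi_\tau(y)=0\}$. Then
\[
\frac{\int H\,\omega_R^n}{\int\omega_R^n}\geq\delta\sum_{k\geq1}\frac{\vol(\pi^*\omega_R-k\delta E)}{\vol(\pi^*\omega_R)}\geq\beta_Y(\omega_R)-\delta.
\]
As $R\to\infty$, the normalized measure $\omega_R^n$ tends to $\mu_0$ in total variation, while $0\leq H\leq\tau_0$. For suitable $R$ we thus have
\[
v_i:=\int H\,d\mu_0\geq\beta^\alpha_{Y_i}(\omega)-2\delta.
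\]
Take $\phi=0$ and $\psi_y=\psi_{H(y)}$ in Definition \ref{admissible}. This shows that $v_i$ times the $i$th basis vector is admissible. Proposition \ref{aux} and Lemma \ref{fmt} now give (ii), on taking $\delta$ small.

(iii) Let $a_i=(1-\delta)Nv_i$. Proposition \ref{aux} gives $\Psi$ with $\Psi\leq-a_i\Lambda_i+O(1)$ for each $i$. By Proposition \ref{restrict}, it is enough to show that
\begin{equation}\label{sumform}
\Psi\leq-(1-\delta)\sum_ia_i\Lambda_i+O(1).
\end{equation}
This is a local statement. Near a point of $X^N$, Demailly's approximation theorem \cite{Dem} gives, for each $k\geq1$, finitely many holomorphic germs $h_j$ such that $|h_j|^2e^{-2k\Psi}$ is integrable and $\Psi\leq\frac1k\log\max_j|h_j|+O(1)$. Let $\mathcal J_i$ be the ideal of $Y_i^N$, and let $k_i=\max\{\lfloor ka_i\rfloor-nN,0\}$. Skoda's theorem (see \cite{DemBook}) gives $h_j\in\bigcap_i\mathcal J_i^{k_i}$.

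The $Y_i^N$ again intersect properly. The local ring is flat over the ring of power series in a regular sequence, and in the latter ring the $\mathcal J_i$ come from ideals generated by disjoint sets of variables. Hence $\bigcap_i\mathcal J_i^{k_i}=\prod_i\mathcal J_i^{k_i}$. Taking $k$ large gives \eqref{sumform}.
\end{proof}

\section{Relations to other work}\label{relations}

Suppose first that $X$ is projective, $\omega$ is an ample class and $b=0$. Then Theorem \ref{main}(iii) is due to Ru and Vojta \cite{RV} for divisors and to Ru and Wang \cite{RW} for subschemes. Part (ii) follows from Cartan's theorem by their filtration method, and Theorem \ref{weighted} is in \cite{HL}. Nochka's theorem for divisors on projective varieties is the subject of the recent preprint \cite{NC}; see also \cite{Bir}. We claim no priority in this case. For hypersurfaces in $\PP^n$, the bound $2n$ had been obtained by potential theory by Eremenko and Sodin \cite{ES}. At the other extreme, Theorem \ref{main}(i) for abelian varieties is the defect relation of \cite{SY,NWY}.

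The new points are the extension to K\"ahler varieties and transcendental classes, and the gain of $b$, which to our knowledge is new for projective varieties as well. Noguchi and Winkelmann \cite{NW} showed that irregularity lowers the number of divisors that a Zariski dense curve can \emph{omit}. Theorem \ref{nochka} shows the same effect for defects.

The use of a high power of $X$ and of the law of large numbers comes from Roth's theorem and from Faltings and W\"ustholz \cite{FW}. The form $\Theta$ imitates the divisors of Vojta and Faltings \cite{Fal}, which McQuillan \cite{McQ} brought to entire curves. Shifts replace derivatives in difference Nevanlinna theory \cite{HKT}. The function $\EE$ of the next section is a K\"ahler analogue of the Chow weights used by Evertse and Ferretti \cite{EF}.

Our results do not reach Griffiths' conjecture, in which the coefficient is governed by the canonical class. That conjecture was recently proved for projective surfaces by Guo, Hou and Xie \cite{GHX} and is open in higher dimension. We also prove nothing here about truncated counting functions.

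\section{A weighted inequality with Seshadri constants}\label{secweighted}

We return to an arbitrary K\"ahler variety. Let $Y_1,\ldots,Y_q$ be horizontal subspaces, so that $\ell\geq1$. Fix numbers $0\leq\gamma_i\leq\epsilon^\alpha_{Y_i}(\omega)$ and put
\[
\bt(x)=(\gamma_1\lambda_{Y_1}(x),\ldots,\gamma_q\lambda_{Y_q}(x)).
\]
For $\bt\in\RR^q_{\geq0}$, write $|\bt|=\sum_it_i$ and $(\bt-s)^+=(\max\{t_i-s,0\})_i$. The \emph{support} of $\bt$ is $\{i:t_i>0\}$, and $\one_I$ is the indicator vector of $I$.

\begin{proposition}\label{chow}
There is a continuous, convex, positively homogeneous function $\EE$ on $\RR^q_{\geq0}$ with the following properties.
\begin{enumerate}
\item[(a)] $0\leq\EE(\bt)\leq(\ell+1)\max_it_i$.
\item[(b)] If $I$ contains the support of $\bt$ and $s\geq0$, then $\EE(\bt+s\one_I)\geq\EE(\bt)+s\,\kappa(I)$.
\item[(c)] For every $\eps>0$, we have $\oint_r\EE(\bt\circ f)\lexc(\ell+1+\eps)T(r)$.
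\end{enumerate}
\end{proposition}

\begin{proof}
We work on $\tilde X$, and write $\theta=\pi^*\omega$ and $\omega_\delta=\theta+\delta\tilde\omega$ with $\delta>0$ small. We first construct a function $\EE_\delta$ for which (b) and (c) hold up to $O(\delta)$.

\emph{Construction.} For large $R$, all the classes $\omega_\delta+R\pi^*\chi-\gamma_iE_i$ are K\"ahler. So there are $(\omega_\delta+R\pi^*\chi)$-psh functions $\varphi_i\leq0$ with $\varphi_i-\gamma_i\log\|s_{E_i}\|$ smooth. Put $\varphi_0=0$ and $u_0=0$. Fix $K>0$ with $K\gamma_i\geq4$ whenever $\gamma_i>0$. For $\bu\in\RR^q$, define
\[
\phi_\bu=\frac1K\log\sum_{i=0}^qe^{K(\varphi_i+u_i)},\qquad\xi_i=e^{K(\varphi_i+u_i-\phi_\bu)}.
\]
Then $\phi_\bu$ is $(\omega_\delta+R\pi^*\chi)$-psh of class $C^2$, and $\sum_{i=0}^q\xi_i=1$. By concavity of the logarithm,
\[
\psi_y:=\sum_{\xi_i(y)>0}\xi_i(y)\left(\varphi_i+u_i-\tfrac1K\log\xi_i(y)\right)\leq\phi_\bu,
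\]
with equality at $y$. Hence the vector
\begin{equation}\label{bary}
\left(\gamma_i\int\xi_i\,d\mu_{\phi_\bu}\right)_{1\leq i\leq q}
\end{equation}
is admissible on $(\tilde X,\omega_\delta)$.

For general $a\in A$, the fiber $\tilde F_a$ of $\tilde X\to A$ is a compact K\"ahler manifold, possibly disconnected. Its volume $V=\int_{\tilde F_a}\omega_\delta^\ell$ does not depend on $a$. The Monge-Amp\`ere energy $\mathsf M_a$ of bounded $\omega_\delta$-psh functions on $\tilde F_a$ is determined by $\mathsf M_a(0)=0$ and
\begin{equation}\label{cocycle}
\mathsf M_a(\phi)-\mathsf M_a(\phi')=\frac1{(\ell+1)V}\sum_{k=0}^\ell\int_{\tilde F_a}(\phi-\phi')\,(\omega_\delta+dd^c\phi)^k\wedge(\omega_\delta+dd^c\phi')^{\ell-k}.
\end{equation}
It is increasing, it commutes with adding constants, and its differential at $\phi$ is $(\omega_\delta+dd^c\phi)^\ell/V$. It is also subharmonic along plurisubharmonic families; see \cite{BBGZ} for these facts. Since $\phi_{\operatorname{Re}\zeta}(x)$ is $\omega_\delta$-psh jointly in $(x,\zeta)\in\tilde F_a\times\CC^q$, the function $\bu\mapsto\mathsf M_a(\phi_\bu)$ is convex.

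Let $P(\bu)$ be the average of $\mathsf M_a(\phi_\bu)$ for the Haar measure of $A$. Then $P$ is convex, and $\partial P/\partial u_i=\int\xi_i\,d\mu_{\phi_\bu}$ by Fubini's theorem. Define
\[
\EE_\delta(\bt)=(\ell+1)\lim_{\rho\to\infty}\frac{P(\rho\bt)}\rho=(\ell+1)\sup_\bu\langle\nabla P(\bu),\bt\rangle.
\]
The coordinates of $\nabla P$ are nonnegative with sum at most $1$. So $\EE_\delta$ is convex, homogeneous, Lipschitz uniformly in $\delta$, and satisfies (a). Approximate the bounded set $\nabla P(\RR^q)$ by a finite subset, and apply Proposition \ref{aux} to the corresponding vectors \eqref{bary}. With Lemma \ref{fmt} we obtain
\begin{equation}\label{cdelta}
\oint_r\EE_\delta(\bt\circ f)\lexc(\ell+1+O(\delta))T(r).
\end{equation}

\emph{The lower bound.} Let $I\neq\emptyset$ contain the support of $\bt$, and let $s>0$. Fix a general $a$, and put $F_a=\alpha^{-1}(a)$. For $\rho>0$ and $\tau\geq0$, put
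\[
\psi=\max_{i\in I}(\varphi_i+\rho t_i),\qquad\psi^\tau=\max\{\psi,-\tau\},\qquad
K_\tau=\tilde F_a\cap\{\max_{i\in I}\varphi_i\leq-\tau\}.
\]
Since all $\varphi_i\leq0$, we have $\phi_{\rho\bt}=\psi^0+O(1)$ and $\phi_{\rho(\bt+s\one_I)}=\rho s+\psi^{\rho s}+O(1)$, uniformly in $\rho$. Fix $\tau$ and let $\rho s>\tau$. As $|\psi^0-\psi^\tau|\leq\tau$, we get
\begin{equation}\label{diff}
\mathsf M_a(\phi_{\rho(\bt+s\one_I)})-\mathsf M_a(\phi_{\rho\bt})=\rho s-\left(\mathsf M_a(\psi^\tau)-\mathsf M_a(\psi^{\rho s})\right)+O_\tau(1).
\end{equation}
The difference $\psi^\tau-\psi^{\rho s}$ lies in $[0,\rho s]$ and vanishes outside the open set $\{\psi<-\tau\}\subset K_\tau$. On that open set $\psi^\tau$ is constant. So \eqref{cocycle} gives
\begin{equation}\label{bound}
\mathsf M_a(\psi^\tau)-\mathsf M_a(\psi^{\rho s})\leq\frac{\rho s}{\ell+1}\sum_{k=0}^\ell\ \sup_S\frac1V\int_{K_\tau}\omega_\delta^k\wedge S,
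\end{equation}
where $S$ runs over the closed positive currents on $\tilde F_a$ in the class $\omega_\delta^{\ell-k}$.

Each supremum is at most $1$. Suppose that $k>\dim(Y_I\cap F_a)$. The current $\pi_*S$ is closed and positive of bidimension $(k,k)$, so it has no mass on $Y_I\cap F_a$. Hence $\theta^k\wedge S$ has no mass on $\bigcap_\tau K_\tau\subset\pi^{-1}(\Supp Y_I)$. The currents $S$ form a weakly compact set, and the $K_\tau$ are compact and decreasing. It follows that $\sup_S\int_{K_\tau}\theta^k\wedge S\to0$ as $\tau\to\infty$. In addition, the positive measure $(\omega_\delta^k-\theta^k)\wedge S$ has mass $O(\delta)V$, as one computes in cohomology. So for such $k$ the supremum in \eqref{bound} is $O(\delta)$ once $\tau$ is large.

There remain $\dim(Y_I\cap F_a)+1=\ell+1-\kappa(I)$ values of $k$. Divide \eqref{diff} by $\rho$, let $\rho\to\infty$, and average over $a$ using dominated convergence. The result is
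\begin{equation}\label{bdelta}
\EE_\delta(\bt+s\one_I)\geq\EE_\delta(\bt)+s\,(\kappa(I)-O(\delta)).
\end{equation}

Finally, along a sequence $\delta\to0$ the functions $\EE_\delta$ converge locally uniformly to a function $\EE$. Property (a) is clear, and (b) follows from \eqref{bdelta}. By homogeneity $|\EE(\bt)-\EE_\delta(\bt)|\leq o(1)|\bt|$, so (c) follows from \eqref{cdelta} and Lemma \ref{fmt}.
\end{proof}

We record two consequences. First, let $I_\tau=\{i:t_i>\tau\}$. Applying (b) on each interval where $I_\tau$ is constant gives
\begin{equation}\label{layer}
\EE(\bt)\geq\EE((\bt-s)^+)+\int_0^s\kappa(I_\tau)\,d\tau\qquad(s\geq0).
\end{equation}

Second, call a vector \emph{horizontal} if its support $I$ satisfies $\kappa(I)\leq\ell$. Let $s(x)$ be the maximum of $\min_{i\in I}t_i(x)$ over all $I$ with $\kappa(I)=\ell+1$, or $0$ if there is no such $I$. For these $I$, the intersection $Y_I$ is empty or vertical. By Theorem \ref{main}(i),
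\begin{equation}\label{horiz}
(\bt(x)-s(x))^+\text{ is horizontal,}\qquad\oint_rs\circ f\lexc\eps\,T(r)\quad\text{for all }\eps>0.
\end{equation}
Here and below $x$ lies outside all the $Y_i$, which excludes only finitely many points on each circle.

\begin{proof}[Proof of Theorem \ref{weighted}]
Take $\gamma_i=\epsilon^\alpha_{Y_i}(\omega)$. If $\bt$ is horizontal and $J$ is as in the theorem, then \eqref{layer} gives
\[
\sum_{j\in J}c_jt_j=\int_0^\infty\sum_{j\in J\cap I_\tau}c_j\,d\tau\leq\Delta\int_0^\infty\kappa(I_\tau)\,d\tau\leq\Delta\,\EE(\bt).
\]
Applying this to $(\bt(x)-s(x))^+$, we find
\[
\sum_{j\in J}c_jt_j(x)\leq\Delta\,\EE(\bt(x))+s(x)\sum_{i=1}^qc_i.
\]
Now use Proposition \ref{chow}(c) and \eqref{horiz}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{moving}]
Take $\omega=\omega_{FS}+\delta\omega_A$ with $\delta$ small. The class of $D_i$ differs from $d_i\omega_{FS}$ by a class from $A$, so $\epsilon^\alpha_{D_i}(\omega)=1/d_i$. Apply Theorem \ref{weighted} with $c_i=\Delta=1$.
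\end{proof}

\section{The inequality of Nochka-type}\label{secnochka}

We keep the notation of Section \ref{secweighted}. In the next lemma the numbers $\sigma-u_i$ serve as Nochka weights. The convexity of $\EE$ replaces the subadditivity of codimension that is assumed in Theorem \ref{tHL}.

\begin{lemma}\label{weights}
Let $\nu\geq0$ be an integer such that $|I|\leq\kappa(I)+\nu$ whenever $\kappa(I)\leq\ell$. Put $B=\ell+1+2\nu$, and assume that $q\geq B$. For every $\eps>0$ there are $\sigma>0$ and $\bu\in\RR^q_{\geq0}$ such that
\[
\ell+1+|\bu|\leq\sigma(B+\eps)
\]
and
\begin{equation}\label{wt}
\sigma|\bt|\leq\EE(\bt)+\langle\bu,\bt\rangle
\end{equation}
for every horizontal vector $\bt$.
\end{lemma}

\begin{proof}
For $\sigma>0$, maximize
\[
Q_\sigma(\bu)=\sigma|\bu|-\EE(\bu)-\tfrac12\sum_iu_i^2
\]
over the closed set of $\bu\in\RR^q_{\geq0}$ with at most $B$ nonzero coordinates. Choose a maximizer $\bu_\sigma$, and let $S=S_\sigma$ be its support. Adding the inequalities $Q_\sigma(\bu_\sigma)\geq Q_\sigma(\bu_{\sigma'})$ and $Q_{\sigma'}(\bu_{\sigma'})\geq Q_{\sigma'}(\bu_\sigma)$ shows that $|\bu_\sigma|$ is nondecreasing in $\sigma$.

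Suppose that the union of $S$ and the support of $\bt$ has at most $B$ elements. Compare $\bu_\sigma$ with $\bu_\sigma+s\bt$, use $\EE(\bu_\sigma+s\bt)\leq\EE(\bu_\sigma)+s\EE(\bt)$, and let $s\downarrow0$. This proves \eqref{wt} for such $\bt$, with $\bu=\bu_\sigma$. In particular, take $\bt=\one_{S'}$ with $S'\supset S$ and $|S'|=B$. Then Proposition \ref{chow}(a) gives
\begin{equation}\label{up}
\sigma B\leq\ell+1+|\bu_\sigma|.
\end{equation}
Next compare $\bu_\sigma$ with $\bu_\sigma-s\one_S$ for small $s>0$. Proposition \ref{chow}(b) gives
\begin{equation}\label{down}
\kappa(S)+|\bu_\sigma|\leq\sigma|S|.
\end{equation}

Call $\sigma$ \emph{good} if $\kappa(S_\sigma)\leq\ell$. For good $\sigma$, put $k=B-|S|$. Then $k\geq\nu+1$, and \eqref{up} and \eqref{down} yield
\begin{equation}\label{slope}
\sigma k\leq\ell+1-\kappa(S)\leq\ell+1+\nu-|S|=k-\nu.
\end{equation}
In particular, every good $\sigma$ is at most $1$.

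We claim that for good $\sigma$, inequality \eqref{wt} holds for all horizontal $\bt$. Let $s\geq0$ be the least number with $|I_s|\leq k$. We have already proved \eqref{wt} for $\bt'=(\bt-s)^+$. For $0\leq\tau<s$ we have $|I_\tau|>k$ and $\kappa(I_\tau)\leq\ell$. By \eqref{slope}, $(1-\sigma)|I_\tau|\geq(1-\sigma)k\geq\nu$. Hence $\sigma|I_\tau|\leq|I_\tau|-\nu\leq\kappa(I_\tau)$. Using \eqref{layer}, we obtain
\begin{align*}
\sigma|\bt|=\sigma|\bt'|+\int_0^s\sigma|I_\tau|\,d\tau
&\leq\EE(\bt')+\langle\bu_\sigma,\bt'\rangle+\int_0^s\kappa(I_\tau)\,d\tau\\
&\leq\EE(\bt)+\langle\bu_\sigma,\bt\rangle.
\end{align*}
This proves the claim.

If $\sigma'$ is not good, then \eqref{down} gives $\ell+1+|\bu_{\sigma'}|\leq\sigma'B$. So the infimum $\sigma_0$ of all such $\sigma'$ lies in $[(\ell+1)/B,1]$. Every $\sigma\in(0,\sigma_0)$ is good, and by monotonicity it satisfies $\ell+1+|\bu_\sigma|\leq\sigma_0B$. It remains to take $\sigma$ close to $\sigma_0$.
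\end{proof}

\begin{proof}[Proof of Theorem \ref{nochka}]
By Theorem \ref{main}(i), we may discard the vertical $Y_i$. Take $\gamma_i=\epsilon_{Y_i}(\omega)$ and $\nu=m-n$, so that
\[
B=\ell+1+2\nu=2m-n+1-b.
\]
If $q<B$, the theorem follows from Lemma \ref{fmt}. Assume that $q\geq B$. If $\kappa(I)\leq\ell$, then $Y_I$ is nonempty. Hence $|I|\leq m$ and $|I|\leq\codim Y_I+\nu\leq\kappa(I)+\nu$. So Lemma \ref{weights} applies. Using it for $(\bt(x)-s(x))^+$, together with \eqref{layer}, we get
\[
\sigma|\bt(x)|\leq\EE(\bt(x))+\langle\bu,\bt(x)\rangle+\sigma q\,s(x).
\]
Put $x=f(z)$ and take the mean over $|z|=r$. We bound the three terms on the right by Proposition \ref{chow}(c), Lemma \ref{fmt} and \eqref{horiz}, respectively. For every $\eps'>0$ this gives
\[
\sigma\sum_{i=1}^q\epsilon_{Y_i}(\omega)\,m_f(r,Y_i)\lexc(\ell+1+|\bu|+\eps')T(r)\leq(\sigma(B+\eps)+\eps')T(r).
\]
Take $\eps'=\sigma\eps$ and divide by $\sigma$. Since $\eps$ is arbitrary, the theorem follows.
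\end{proof}

\end{document}
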